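\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fc}{\mathfrak c}
\nc{\fa}{\mathfrak a}\nc{\fn}{\mathfrak n}
\nc{\fgl}{\mathfrak{gl}}\nc{\fsl}{\mathfrak{sl}}
\nc{\fsp}{\mathfrak{sp}}\nc{\osp}{\mathfrak{osp}}
\nc{\fhg}{\hat{\fg}}
\nc{\cC}{\mathcal C}\nc{\cD}{\mathcal D}\nc{\cT}{\mathcal T}
\nc{\cF}{\mathcal F}\nc{\YD}{\mathcal{YD}}
\nc{\CC}{\mathbb C}\nc{\QQ}{\mathbb Q}\nc{\ZZ}{\mathbb Z}
\nc{\Hom}{\operatorname{Hom}}\nc{\End}{\operatorname{End}}
\nc{\gr}{\operatorname{gr}}\nc{\id}{\operatorname{id}}
\nc{\tr}{\operatorname{tr}}\nc{\ch}{\operatorname{ch}}
\nc{\ev}{\operatorname{ev}}\nc{\pr}{\operatorname{pr}}
\nc{\act}{\operatorname{act}}\nc{\ad}{\operatorname{ad}}
\nc{\Kill}{\operatorname{Kill}}\nc{\Gr}{\operatorname{Gr}}
\nc{\one}{\mathbf 1}\nc{\bx}{\boxtimes}
\nc{\ket}[1]{|#1\rangle}
\newenvironment{thm}[1]{\label{#1}{\bf Theorem.\ }\em}{\par}
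\newenvironment{prop}[1]{\label{#1}{\bf Proposition.\ }\em}{\par}
\newenvironment{lem}[1]{\label{#1}{\bf Lemma.\ }\em}{\par}
\newenvironment{cor}[1]{\label{#1}{\bf Corollary.\ }\em}{\par}

\begin{document}
\setcounter{section}{-1}

\title[Rigidity and fusion rules]{Rigidity and fusion rules for the affine Lie
superalgebras $\fgl(m|n)\hat{}$ and $\osp(2|2n)\hat{}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the finitely generated ordinary modules over the simple affine
vertex superalgebra of $\fgl(m|n)$ of an integer level $k\geq n$ form a rigid
braided tensor category. We identify it with the category of representations of
a quantum supergroup whose even part is partly semisimplified. The same holds
for $\osp(2|2n)$ at all positive integer levels and, in both cases, at
fractional levels which are admissible for the even part. This determines the
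fusion rules.
\end{abstract}

\maketitle

\section{Introduction}
In~\cite{KW1} V.~Kac and M.~Wakimoto started to extend the theory of
integrable modules from affine Lie algebras to affine Lie superalgebras. For Lie
algebras this theory gives the characters, their modular transformations and
the fusion rules. In the super case even the character formula for the trivial
module, that is the denominator identity, is a difficult statement. M.~Gorelik
proved it for $\fgl(2|2)\hat{}$ in~\cite{G1}; other cases are treated
in~\cite{G2}, \cite{GR}. The characters of many integrable modules were then
found in~\cite{GK}, and their modular properties were studied in~\cite{KW2}.

The subject of this paper is fusion. One wants to know whether the modules form
a rigid braided tensor category and, if so, which one. Answers have been
obtained for

(a) affine Lie algebras at negative levels, where the category is that of a
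quantum group~\cite{KL}, and at positive integer and admissible levels, where
it is a fusion category~\cite{F}, \cite{H}, \cite{CHY}, \cite{C}, \cite{EP};

(b) $\fgl(1|1)\hat{}$ and its simple current extensions~\cite{CMY1}, \cite{CLR};

(c) $\osp(1|2n)\hat{}$ at irrational levels~\cite{CMY2}.

A braided tensor structure is also known at certain levels where the category
is finite and semisimple~\cite{LiW}. Integrable modules over $\fgl(m|n)\hat{}$
behave differently: the simple ones come in continuous families and have
non-trivial extensions. Here we solve the problem for all superalgebras of
type~I listed below, in every rank.

Let $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$ be $\fgl(m|n)$, $\fsl(m|n)$ with
$m\neq n$, or $\osp(2|2n)$, where $m,n\geq1$. Set $d:=\dim\fg_1$. Write
$\fg_0=\fc\oplus\fg^{\#}\oplus\fg^{\flat}$, where $\fc$ is the centre and
$$\begin{array}{lllll}
\fg^{\#}=\fsl_m,&\fg^{\flat}=\fsl_n,&h^{\#}=m,&h^{\vee}=m-n&
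\text{ for }\fgl(m|n),\ \fsl(m|n);\\
\fg^{\#}=\fsp_{2n},&\fg^{\flat}=0,&h^{\#}=n+1,&h^{\vee}=n&
\text{ for }\osp(2|2n).\end{array}$$
Throughout the paper the level is $k=\kappa-h^{\vee}$, where $\kappa=p/u$ for
coprime positive integers $p,u$ such that
\begin{equation}\label{adm}
p\geq h^{\#},\qquad\text{and $p>2n$ if $\fg=\osp(2|2n)$ and $u$ is even.}
\end{equation}
This means that $\kappa-h^{\#}$ is an admissible level for $\fg^{\#}$. The
case $u=1$ gives the integer levels $k\geq n$ for $\fgl(m|n)$ and $k\geq 1$ for
$\osp(2|2n)$. We do not assume that $m\geq n$.

Let $V$ be the simple affine vertex superalgebra of $\fg$ of level $k$, and let
$\cC$ be the category of finitely generated ordinary $V$-modules
(see~\ref{ordinary}). For $u=1$ these modules are integrable;
see~\cite{GS} for the converse. Let $\cD$ be the same category for the Lie
algebra $\fg_0$, with the same $\kappa$. The category $\cD$ is known from (a).
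It is the product of the category of Fock modules for $\fc$, a fusion category
for $\fg^{\#}$, the category of representations of the quantum group of
$\fg^{\flat}$ at a root of unity, and the category of superspaces.

\medskip\noindent{\bf Theorem.} {\em
{\rm (i)} All objects of $\cC$ have finite length, and $\cC$ is a rigid braided
tensor category. In particular, the fusion product $\bx$ is exact.

{\rm (ii)} There is a graded Hopf algebra $B=B(0)\oplus\dots\oplus B(d)$ in
$\cD$, with $B(0)=\one$, such that $\cC$ is equivalent, as a braided tensor
category, to the category $\YD(B)$ of Yetter--Drinfeld $B$-modules in $\cD$.

{\rm (iii)} If $p>h^{\#}$, then $B$ is the Nichols algebra of the simple
object of $\cD$ whose top level is $\fg_{-1}$.}

\medskip
If one replaces $\cD$ by the category of $U_q(\fg_0)$-modules for generic $q$,
the construction in (ii), (iii) is the double bosonization~\cite{Ma} which
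produces $U_q(\fg)$. Thus the Theorem is a Kazhdan--Lusztig correspondence for
$\fg$, in which the factor $\fg^{\#}$ is semisimplified as in~\cite{F}.

The Theorem reduces the fusion product of any two simple modules, typical or
not, to a computation in $\cD$ (Corollary~\ref{fusion}). For $\fgl(m|n)$ and
$p>m$ we find $B$ explicitly. Its class in the Grothendieck ring of $\cD$ is
the odd part $R_1=\prod_{\beta}(1+e^{-\beta})$ of the Weyl denominator. For
example, if $\xi,\zeta\in\fc^*$ are in general position, then, up to parity,
\begin{equation}\label{example}
L(\xi)\bx L(\zeta)\cong\bigoplus_{\nu}
L\Bigl(\xi+\zeta+\sum_j\nu'_j\delta_j-\sum_i\nu_i\varepsilon_{m+1-i}\Bigr),
\end{equation}
where $\nu$ runs over the partitions $n\geq\nu_1\geq\dots\geq\nu_m\geq0$ with
$\nu_1-\nu_m\leq p-m$, and $\nu'$ is the transposed partition.

The proof uses the free fermion realization $V\subset A$ of T.~Quella and
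V.~Schomerus~\cite{QS}. The plan of recovering a category from the local
modules over a free field algebra, by means of a Hopf algebra and a relative
centre, is due to T.~Creutzig, S.~Lentner and M.~Rupert~\cite{CLR}, \cite{Le}.
Partly semisimplified quantum supergroups have appeared in the study of weight
modules over $\fsl_2\hat{}$; see the account in~\cite{CDS}. Conditions under
which rigidity descends from $A$ to $V$ are given in~\cite{CMSY}. The
difficulty is to verify the hypotheses of such results without knowing the
category in advance. We overcome it in two steps. A twist by a generic
invertible $A$-module shows that every $A$-module has a filtration with local
quotients (Proposition~\ref{filtration}). A comparison of the lowest terms of
this filtration for two bimodules shows that $A$ is rigid
(Proposition~\ref{Arigid}). No Knizhnik--Zamolodchikov equation has to be
solved, and no character formula is used. The method does not apply to the
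levels $0<k<n$ of $\fgl(m|n)$, nor to superalgebras of type~II.

Section 1 contains the notation and the free field realization. The Theorem is
proved in Section 2, and the fusion rules are deduced in Section 3.

\section{Notation}
\subsection{Root system}
Let $\fh\subset\fg_0$ be a Cartan subalgebra. We normalize the invariant form by
$(\varepsilon_i,\varepsilon_i)=1=-(\delta_j,\delta_j)$ for $\fgl(m|n)$ and
$\fsl(m|n)$, and by $(\delta_j,\delta_j)=\frac12=-(\varepsilon,\varepsilon)$ for
$\osp(2|2n)$. The set $\Delta_1^+$ of roots of $\fg_1$ is
$\{\varepsilon_i-\delta_j\}$ or $\{\varepsilon\pm\delta_j\}$. We use the
standard Borel subalgebra $\fh\oplus\fn_0\oplus\fg_1$; its odd simple root
$\beta_0$ is $\varepsilon_m-\delta_1$ or $\varepsilon-\delta_1$. As usual,
$\rho=\rho_0-\rho_1$. One has $(2\rho_1,\beta)=-h^{\vee}$ for
$\beta\in\Delta_1^+$.

Fix $H\in\fc$ acting on $\fg_j$ by $j$. The eigenvalues of $H$ are called
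{\em charges}. We order $\CC$ lexicographically. There is an automorphism of
$\fg$ which preserves $\fh$ and the form and sends $H$ to $-H$.

For all $\beta\in\Delta_1^+$ one has
\begin{equation}\label{typ}
(\rho,\beta)\notin\kappa\ZZ_{>0};\qquad
(\rho-\beta_0,\beta)\notin\kappa\ZZ_{>0}\ \text{ if }p>h^{\#}.
\end{equation}
Indeed, in type $A$ these numbers are integers not exceeding $m-1$ and $m$
respectively, whereas an integer in $\kappa\ZZ_{>0}$ is at least $p$. For
$\osp(2|2n)$ they lie in $\frac12\ZZ$ and do not exceed $n$, with the
exception of $(\rho-\beta_0,\varepsilon+\delta_1)=n+1$; and by~(\ref{adm}) all
elements of $\kappa\ZZ_{>0}\cap\frac12\ZZ$ exceed $n$.

\subsection{Categories}
\subsubsection{}\label{ordinary}
For $\fa=\fg$ or $\fg_0$ let $\hat{\fa}$ be the affinization defined by the form
$\kappa(\,,)-\frac12\Kill_{\fa}$, and write $a[r]:=at^r$. For $\fa=\fg$ we
denote this form by $\Lambda$; it equals $k(\,,)$ on $\fg_1\times\fg_{-1}$. Let
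$V^{\kappa}(\fa)$ be the universal vertex superalgebra and $V_{\kappa}(\fa)$ its
simple quotient, with the Sugawara conformal vector. Thus $V=V_{\kappa}(\fg)$.

A module is {\em ordinary} if it is $\ZZ_2$-graded, $\fh$-semisimple, and is a
sum of finite-dimensional generalized eigenspaces of $L_0$, the eigenvalues
being bounded below in each coset of $\ZZ$. Morphisms are even. The categories
$\cC$ and $\cD$ consist of the finitely generated ordinary modules over $V$ and
$V_{\kappa}(\fg_0)$. We denote the contragredient of $X$ by $X'$; note that
$V'\cong V$.

Let $\lambda\in\fh^*$ be dominant integral for $\fg_0$. We denote by $K(\lambda)$
the Kac module over $\fg$, and by $E(\lambda)$ and $L(\lambda)$ the simple
modules over $\hat{\fg}_0$ and $\fhg$ of highest weight $\lambda$. The parity
of the highest vector is suppressed in the notation. The lowest eigenspace of
$L_0$ is called the {\em top level}. On the top level of $L(\lambda)$ the
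operator $L_0$ equals $h_{\lambda}:=(\lambda+2\rho,\lambda)/2\kappa$.

\subsubsection{}\label{known}
We use the following known results. As in~\cite{CMY1}, \cite{CMOY}, the
first two are applied to superalgebras with the usual sign rule.

(T1) If the $C_1$-cofinite grading-restricted generalized modules over a vertex
operator superalgebra $V$ are closed under taking contragredients, then they form
a braided tensor category with the product $\bx$ of~\cite{HLZ} and the twist
$e^{2\pi iL_0}$ (\cite{CMOY}, Section 2). For affine algebras,
$C_1$-cofinite means finitely generated. If $V'\cong V$, then
(see~\cite{ALSW})
$$\Hom(U\bx X,Y)=\Hom(U,[X,Y]),\ \text{ where }[X,Y]:=(X\bx Y')'.$$
In particular, $\bx$ is right exact and $[X,V]=X'$. We denote the braiding by $c$.

(T2) A conformal extension $A$ of $V$ lying in such a category is a commutative
algebra in it. The modules over the vertex algebra $A$ which lie in this
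category are the {\em local} modules over this algebra, that is, the modules
whose action is unchanged by the double braiding. Their fusion product is
$\otimes_A$, with the braiding induced by $c$~\cite{CKM}.

(T3) The category $\cD$ is a rigid braided tensor category, and its objects have
finite length. It is the Deligne product of the categories listed in the
Introduction~\cite{Mc}. For $\fg^{\flat}$, where the shifted level is
$-\kappa<0$, see~\cite{KL}, \cite{Zh}; the universal vertex algebra is simple
in this case. For $\fg^{\#}$ the category is semisimple with finitely many
simple objects~\cite{Ar}, \cite{CHY}, and it is rigid~\cite{H}, \cite{C},
\cite{EP}. For $\fg^{\#}=\fsl_m$ its highest weights and fusion rules are those
of the integer level $p-m$~\cite{C}.

We denote the product in $\cD$ by $\otimes$ and the unit by $\one$. Charge
defines a tensor grading $\cD=\bigoplus_{a\in\CC}\cD_a$.

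\subsection{Free fields}
Let $\cF$ be the vertex superalgebra generated by the odd fields
$b_x(z)=\sum b_{x,r}z^{-r-1}$ and $c_y(z)=\sum c_{y,r}z^{-r}$, where
$x\in\fg_1$, $y\in\fg_{-1}$, and the only non-zero brackets are
$[b_{x,r},c_{y,s}]=(x,y)\delta_{r,-s}$. We write $b_r,c_s$ when $x,y$ are
arbitrary. For $a\in\fg_0$ let $\theta_a\in\cF$ be the normally ordered bilinear
current which acts on $b,c$ by $\ad a$. These currents have level
$\tr_{\fg_1}(\ad a\ad a')$. Let $J_a$ be the currents of $V^{\kappa}(\fg_0)$.
The next lemma is due to~\cite{QS}; we include a short proof.

\subsubsection{}\begin{lem}{free}
There is a conformal homomorphism
$\pi:V^{\kappa}(\fg)\to V^{\kappa}(\fg_0)\otimes\cF$ such that $\pi(x)=b_x$ for
$x\in\fg_1$ and $\pi(a)=J_a+\theta_a$ for $a\in\fg_0$. The conformal vector of
the target is the sum of the Sugawara vector, the vector which gives $b,c$ the
weights $1,0$, and $\partial J_{\eta}$ for some $\eta\in\fc$.
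\end{lem}
\begin{proof}
Since $\Kill_{\fg}=\Kill_{\fg_0}-2\tr_{\fg_1}$ on $\fg_0$, the formulas define a
homomorphism on the subalgebra generated by $\fg_0\oplus\fg_1$. The operators
$b_r$, $r\geq0$, are the partial derivatives in the odd variables $c_{-r}$.
Therefore
\begin{equation}\label{neg}
\text{a vector of negative charge killed by all $b_r$, $r\geq0$, is zero.}
\end{equation}
For $y\in\fg_{-1}$ the vectors $\pi(x[r]y[-1]\ket0)$, where $x\in\fg_1$,
$r\geq0$, are the components of a closed one-form in these variables. By the
Poincar\'e lemma they are equal to $b_{x,r}\pi(y)$ for a unique $\pi(y)$ of
conformal weight $1$ and charge $-1$.

Thus $D(v,w):=[\pi(v)_{\lambda}\pi(w)]-\pi[v_{\lambda}w]$ vanishes if $v$ or $w$
lies in $\fg_1$, or if both lie in $\fg_0$. By the Jacobi identity,
$D(\fg_0,\fg_{-1})$ commutes with the fields $b$, so it is zero
by~(\ref{neg}). The same argument then gives $D(\fg_{-1},\fg_{-1})=0$.

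The scalar $L_1\pi(a)$ is a $\fg_0$-invariant linear function of $a\in\fg_0$,
so it vanishes for a suitable $\eta$. Then
$b_{x,0}L_1\pi(y)=L_1\pi([x,y])=0$, whence $L_1\pi(y)=0$. So $\pi(\fg)$ consists
of primary fields of weight one, and the difference of the two conformal
vectors commutes with them. This difference has charge $0$ and commutes with
$b$, so it lies in $V^{\kappa}(\fg_0)$. It is central there, hence zero.
\end{proof}

\subsection{The modules $W(E)$}
For an ordinary $V^{\kappa}(\fg_0)$-module $E$ we view $W(E):=E\otimes\cF$ as a
$\fhg$-module. For $N\in\ZZ$ let $\ket N\in\cF$ be the vector killed by $b_r$,
$r\geq-N$, and by $c_s$, $s>N$. It is proportional to the product of all
$d$ modes $b_{-N}$ applied to $\ket{N-1}$. It has weight $2N\rho_1$ and conformal
weight $dN(N+1)/2$, and it spans the lowest eigenspace of $L_0-(N+\frac12)H$ in
$\cF$. For a $\fhg$-submodule $U\subset W(E)$ set
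$$U^{\natural}:=\{e\in E\mid e\otimes\ket N\in U\ \text{ for }N\gg0\}.$$
Let $\fg^{(N)}$ be the copy of $\fg$ in $\fhg$ given by $x\mapsto x[-N]$,
$y\mapsto y[N]$, $a\mapsto a[0]-N\Lambda(H,a)$.

\subsubsection{}\begin{lem}{fill}
{\rm (i)} $U^{\natural}$ is a $\hat{\fg}_0$-submodule of $E$. It is non-zero if
$U\neq0$.

{\rm (ii)} Let $E$ be generated by a highest vector $e$ of weight $\lambda$, and
set $v_N:=e\otimes\ket N$. Then the vectors $v_N$, $N\in\ZZ$, generate $W(E)$.
The vector $v_{N-1}$ generates $v_N$; and $v_N$ generates $v_{N-1}$ if
$(\lambda+\rho,\beta)\neq N\kappa$ for all $\beta\in\Delta_1^+$.
\end{lem}
\begin{proof}
(i) One has
$a[j](e\otimes\ket N)=J_a[j]e\otimes\ket N+e\otimes\theta_a[j]\ket N$. The vector
$\theta_a[j]\ket N$ is a combination of $\ket N$ and finitely many
$b_rc_s\ket N$ with $r<-N$. For $N'\gg N$ the product of all $b_r$ with
$-N'\leq r<-N$ kills the latter vectors and takes $\ket N$ to $\ket{N'}$. Hence
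$U^{\natural}$ is a submodule.

Take $0\neq v\in U$, and take $N$ such that $c_sv=0$ for $s>N$. Apply to $v$ a
longest monomial in $b_r$, $r\geq-N$, which does not kill it. The result is killed
by all $b_r$, $r\geq -N$, and all $c_s$, $s>N$, so it lies in $E\otimes\ket N$.

(ii) The modes $b_r$ produce all of $\cF$ from the vectors $\ket N$. So the
submodule $U$ generated by the $v_N$ contains $e\otimes\cF$. The space
$\{f\in E\mid f\otimes\cF\subset U\}$ is $\hat{\fg}_0$-stable, so $U=W(E)$.

The vector $v_{N-1}$ lies in the lowest eigenspace of $L_0-(N-\frac12)H$, so it
is killed by $\fg_{-1}[N]$, as well as by $\fn_0$. Its weight with respect to
$\fg^{(N)}$ is $\mu=\lambda+2(N-1)\rho_1-N\Lambda(H,\cdot)$. Let
$x_{\beta}\in\fg_1$, $y_{\beta}\in\fg_{-1}$ be root vectors. By the typicality
formula of~\cite{K}, the operator $\prod y_{\beta}[N]\prod x_{\beta}[-N]$ acts on
$v_{N-1}$ by a non-zero multiple of
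$$\prod_{\beta\in\Delta_1^+}(\mu+\rho_0+\rho_1,\beta)=
\prod_{\beta\in\Delta_1^+}\bigl((\lambda+\rho,\beta)-N\kappa\bigr).$$
This proves (ii), since $v_N$ is proportional to $\prod x_{\beta}[-N]v_{N-1}$.
\end{proof}

\subsubsection{}\begin{cor}{socle}
{\rm (i)} The module $W(E(\lambda))$ is finitely generated. It has a unique
simple submodule $S(\lambda)$, which is generated by $v_N$ for any $N\gg0$. If
$(\lambda+\rho,\beta)\notin\kappa\ZZ_{>0}$ for all $\beta\in\Delta_1^+$, then
$v_0\in S(\lambda)$ and $S(\lambda)=L(\lambda)$.

{\rm (ii)} The map $\pi$ embeds $V$ in $A:=V_{\kappa}(\fg_0)\otimes\cF$, as the
socle.

{\rm (iii)} If a submodule $U\subset W(E)$ is a $V$-module, then $U^{\natural}$ is
a $V_{\kappa}(\fg_0)$-module.
\end{cor}
\begin{proof}
The condition in Lemma~\ref{fill}(ii) fails for finitely many $N$ only, and each
non-zero submodule of $W(E(\lambda))$ contains $v_N$ for $N\gg0$. This gives
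(i). Then (ii) follows from~(\ref{typ}).

Apply Lemma~\ref{fill}(i) to the image of $\pi$. For each
$v\in V^{\kappa}(\fg_0)$ we find that $v\otimes\ket N$ lies in this image for
$N\gg0$. If $v$ lies in the maximal ideal, then by (ii) $v\otimes\ket N$ comes
from the maximal ideal of $V^{\kappa}(\fg)$, so it acts on $U$ by zero. Thus
$Y(v,z)e\otimes Y(\ket N,z)\ket{N'}=0$ for $e\in U^{\natural}$ and $N'\gg0$. The
second factor is a non-zero Laurent series, because $\cF$ is simple. Hence
$Y(v,z)e=0$.
\end{proof}

\subsubsection{}\label{generic}
If $\lambda$ is a weight of an ordinary module, the class
$s(\lambda)\in\CC/\QQ$ of $(\lambda,\beta)$ does not depend on
$\beta\in\Delta_1^+$ and does not change when roots are added to $\lambda$. We
call it the {\em degree}. The categories $\cC$ and $\cD$ are direct sums
over the degrees, and degrees add under fusion. A weight, or a module of a
single degree, is {\em generic} if its degree is non-zero.

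\subsubsection{}\begin{lem}{hwgeneric}
If $\lambda$ is generic, then $W(E(\lambda))=L(\lambda)$, and each ordinary
highest weight $V$-module of highest weight $\lambda$ has the form $W(E)$ for a
highest weight module $E\in\cD$. Its top level is $K(\lambda)$.
\end{lem}
\begin{proof}
Since $\kappa\in\QQ$, Lemma~\ref{fill}(ii) shows that, for a generic highest
weight module $E$, each single $v_N$ generates $W(E)$. This gives the first
claim.

Let $E$ be the Weyl module over $\hat{\fg}_0$ of highest weight $\lambda$. Then
$W(E)$ is a quotient of the Weyl module over $\fhg$ induced from $K(\lambda)$.
Their characters coincide, so they are isomorphic. By
Corollary~\ref{socle}(iii) it remains to check that $U=W(U^{\natural})$ for each
submodule $U\subset W(E)$. Choose an exhaustive filtration
$0=E_0\subset E_1\subset\ldots$ of $U^{\natural}$ with highest weight quotients.
The first sentence of the proof gives $W(E_i)\subset U$ by induction on $i$.
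Finally, $U/W(U^{\natural})\subset W(E/U^{\natural})$ is zero by
Lemma~\ref{fill}(i).
\end{proof}

\section{Proof of the Theorem}
\subsection{Finite length}
\subsubsection{}\begin{prop}{simple}
If $L=L(\mu)$ lies in $\cC$, then $L\cong S(\lambda)$, where
$E(\lambda)\in\cD$ and $\mu-\lambda$ is a sum of at most $2d$ roots from
$\Delta_1^+$.
\end{prop}
\begin{proof}
For $t\in\frac12\ZZ_{\geq0}$ grade $\fhg$ by $\ad(L_0-tH)$. Only finitely many
creation operators have negative grade, and they are odd. So $L_0-tH$ has a
lowest eigenspace $L^{[t]}$ in $L$. Since $L$ is simple, $L^{[t]}$ is the space
of vectors killed by the negative part of $\fhg$, and it generates $L$ over the
positive part. It is a simple module over the zero part, which is $\fg^{(t)}$
for $t\in\ZZ$ and $\fg_0$ otherwise.

It follows that $L^{[N-1/2]}$ and $L^{[N+1/2]}$ are the components of lowest and of
highest charge in $L^{[N]}=\bigwedge(\fg_1[-N])L^{[N-1/2]}$. Let
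$\lambda_N+2N\rho_1$ be the highest weight of $L^{[N+1/2]}$. Then $\lambda_0=\mu$,
and $\lambda_{N-1}-\lambda_N$ is a sum of roots from $\Delta_1^+$. We claim that
\begin{equation}\label{bound}
(\mu-\lambda_N)(H)\leq2d.
\end{equation}

Let $f:L\to L^{[N]}$ be the projection along the other eigenspaces. If $a[r]$
has positive grade, then $fa[r-i]=0$ for $i\geq0$. For $v\in V$ and
$w\in L^{[0]}$ the iterate formula therefore gives
$$fY(a[r]v,z)w=\pm z^rfY(v,z)a[0]w.$$
Since $fY(V,z)L^{[0]}\neq0$, we conclude that $fY(V^{[N]},z)L^{[0]}\neq0$. For
$N\geq1$ the space $V^{[N-1/2]}$ is spanned by $v_{N-1}$, so the charges of
$V^{[N]}$ are at least $d(N-1)$. The charges of $L^{[0]}$ are at least
$\mu(H)-d$. Hence $L^{[N]}$ has a charge which is at least $\mu(H)+dN-2d$. This
is~(\ref{bound}).

Consequently $\lambda_N$ takes a constant value $\lambda$ for $N\gg0$. The simple
modules $L$ and $S(\lambda)$ then have the same highest weight with respect to the
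grading with $t=N+\frac12$, so they are isomorphic. By
Corollary~\ref{socle}(iii), $E(\lambda)\in\cD$.
\end{proof}

\subsubsection{}\begin{cor}{length}
Each finitely generated grading-restricted $V$-module has finite length.
\end{cor}
\begin{proof}
It suffices to consider a highest weight module $X$. Let $a$ be the highest
charge of its top level, and let $L(\mu)\cong S(\lambda)$ be a subquotient. By
the PBW theorem, for $N>0$ the eigenvalues of $L_0-NH$ on $X$ are at least
$\mathrm{const}-Na-dN(N-1)/2$. On $v_N\in S(\lambda)$, $N\gg 0$, the eigenvalue is
$h_{\lambda}-N\lambda(H)-dN(N-1)/2$. Hence $\lambda(H)\leq a$ and
$\mu(H)\leq a+2d$. Twisting by the automorphism with $H\mapsto-H$ bounds
$\mu(H)$ from below.

The space $\fc$ is spanned by $H$ and the centre of $\fg$, so $\mu|_{\fc}$ takes
finitely many values. So does the $\fg^{\#}$-component of $\mu$, by
Proposition~\ref{simple} and (T3). The form is negative definite on the weights of
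$\fg^{\flat}$, and $h_{\mu}$ is bounded below. Thus there are finitely many
possibilities for $\mu$. Each $L(\mu)$ has finite multiplicity, since the
eigenspaces of $L_0$ are finite-dimensional.
\end{proof}

\subsubsection{}
Now (T1) applies. The $\fh$-semisimple modules are closed under subquotients,
contragredients and $\bx$, so $\cC$ is a braided tensor category with internal
Homs $[X,Y]$.

By (T2), $A$ is a commutative algebra in $\cC$; its twist is trivial. Since $\cF$
is a free fermion algebra, each module over the vertex algebra $A$ has the form
$E\otimes\cF$, and the intertwining operators are those of the modules $E$. The
term $\partial J_{\eta}$ does not affect $L_{-1}$, so it does not affect the
braided structure. Thus $W$ identifies $\cD$ with the braided category of local
$A$-modules. For $\xi\in\fc^*$ set $M_{\xi}:=W(E(\xi))$. These modules are
invertible: $M_{\xi}\otimes_AM_{\zeta}\cong M_{\xi+\zeta}$ and $M_0=A$.

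\subsection{Generic modules}
\subsubsection{}\label{blocks}
The simple objects of $\cC$ of degree $s\neq0$ are the modules $W(E(\lambda))$
with $E(\lambda)\in\cD$ and $s(\lambda)=s$. If $\nu$ lies in the root lattice,
then $\kappa(h_{\lambda+\nu}-h_{\lambda})\equiv\nu(H)s\bmod\QQ$. So there are no
extensions between $W(E(\lambda))$ and $W(E(\mu))$ unless $\lambda(H)=\mu(H)$.
Therefore a generic $X\in\cC$ has a canonical decomposition $X=\bigoplus_aX_a$,
where the composition factors of $X_a$ lie in $W(\cD_a)$. The numbers $a$ with
$X_a\neq0$ will be called the {\em heights} of $X$.

\subsubsection{}\begin{lem}{product}
{\rm (i)} Let $X,Y$ be generic of heights $a,b$, and let $X\bx Y$ be generic.
Then the heights of $X\bx Y$ lie in $\{a+b-j\mid 0\leq j\leq d\}$.

{\rm (ii)} Let $\xi,\zeta,\xi+\zeta$ be generic, and let $Z$ be the component
of $M_{\xi}\bx M_{\zeta}$ of height $(\xi+\zeta)(H)-j$. Set
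$\fg_-:=t^{-1}\fg[t^{-1}]$. Then the composition factors of the $\fg$-module
$Z/\fg_-Z$, counted with multiplicity, are among the $K(\xi+\zeta+\nu)$, where
$\nu$ runs over the highest weights of the $\fg_0$-module $\bigwedge^j\fg_{-1}$.

{\rm (iii)} For $j=0$ and for $j=d$ the module $Z$ is simple or zero.
\end{lem}
\begin{proof}
By right exactness we may assume that $X,Y$ are simple, with top levels
$\bar X,\bar Y$. Let $w'\in(X\bx Y)'$ vanish on $\fg_-(X\bx Y)$. Consider the
matrix elements $\langle w',x\bx y\rangle$, where $x$ and $y$ are inserted at
$t=1$ and $t=0$. The Jacobi identity for the functions $t^{-r}$ and $(t-1)^{-r}$,
$r>0$, expresses them through the matrix elements with $x\in\bar X$,
$y\in\bar Y$. Hence $(X\bx Y)/\fg_-(X\bx Y)$ is a quotient of the $\fg$-module
$\bar X\otimes\bar Y$.

The product of the Kac modules induced from $\fg_0$-modules $P,Q$ has a
filtration whose quotients are the Kac modules induced from
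$P\otimes Q\otimes\bigwedge^j\fg_{-1}$. In our case these are sums of simple
typical modules. For any $Z\in\cC$, each composition factor of $Z/\fg_-Z$ is the
top level of a composition factor of $Z$, and $Z/\fg_-Z\neq0$ if $Z\neq0$. This
gives (i) and (ii).

For $j=0,d$ the module $Z$ is zero or a highest weight module whose highest
weight lies in $\fc^*$. A highest weight module in $\cD$ with such a weight is
simple, so (iii) follows from Lemma~\ref{hwgeneric}.
\end{proof}

\subsection{Modules over $A$}
From now on $A$-modules are taken in $\cC$, and they need not be local. A local
module is regarded as a bimodule by means of the braiding.

\subsubsection{}\begin{lem}{kernel}
Let $Z$ be a generic left $A$-module with heights $\leq a$. Then the kernel of the
action $A\bx Z\to Z$ has heights $<a$.
\end{lem}
\begin{proof}
Let $I$ be the kernel of the multiplication $A\bx A\to A$; it is a bimodule. The
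kernel in question is a quotient of $I\otimes_AZ$. Choose $\xi,\zeta$ such that
all products $\bx$ below are products of generic modules and are generic. The
bimodule $I_1:=M_{\xi}\otimes_AI\otimes_AM_{\zeta}$ is the kernel of the
surjection $M_{\xi}\bx M_{\zeta}\to M_{\xi+\zeta}$. By
Lemma~\ref{product}(i),(iii), its heights are less than $(\xi+\zeta)(H)$. Now
$$I\otimes_AZ\cong M_{-\xi}\otimes_AI_1\otimes_AM_{-\zeta}\otimes_AZ$$
is a quotient of $M_{-\xi}\bx(I_1\bx(M_{-\zeta}\bx Z))$, and
Lemma~\ref{product}(i) applies.
\end{proof}

\subsubsection{}\begin{prop}{filtration}
Each left $A$-module, right $A$-module or bimodule $Z$ has a unique finite
filtration by submodules (resp., subbimodules) $Z_{\leq a}$, $a\in\CC$, such that
$\gr_aZ:=Z_{\leq a}/Z_{<a}$ is local and lies in $\cD_a$. The functors
$Z\mapsto Z_{\leq a}$ and $Z\mapsto\gr Z\in\cD$ are exact. If $E\in\cD$ is
generic, then
\begin{equation}\label{adj}
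\Hom_{\cC}(W(E),Z)=\Hom_{\cD}(E,\gr Z).
\end{equation}
\end{prop}
\begin{proof}
Each generic simple $V$-module admits an $A$-module structure. So
Lemma~\ref{kernel} and right exactness show that $A\bx X$ has heights $\leq a$
whenever $X\in\cC$ is generic with heights $\leq a$. Hence, for a generic $Z$,
the sum $Z_{\leq a}:=\bigoplus_{b\leq a}Z_b$ is $A$-stable.

Suppose that $Z=Z_a$. By Lemma~\ref{kernel}, the action maps $(A\bx Z)_a$
isomorphically onto $Z$. It is therefore the inverse of the map given by the
unit of $A$, and it is zero on the other components. Thus the action is determined
by the $V$-module $Z$, and every $V$-morphism between two such $A$-modules is
$A$-linear. In particular the twist of $Z$ is $A$-linear. Since the twist of $A$
is trivial, the balancing identity shows that $Z$ is local. The braiding turns
right actions into left actions, so the same holds for right modules. For a
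bimodule the two actions agree, by uniqueness. This proves~(\ref{adj}) and the
existence of the filtration in the generic case.

If $Z$ has degree $0$, tensor it over $A$ with a generic $M_{\xi}$, filter the
result, and tensor with $M_{-\xi}$. In all cases the composition factors of $Z$ are
simple objects of $\cD$, and $Z_{\leq a}$ is the largest submodule whose
composition factors have charges $\leq a$. Uniqueness and exactness follow.
\end{proof}

\subsubsection{}\label{AA}
One has $M_{\xi}\bx M_{\zeta}=M_{\xi}\otimes_A(A\bx A)\otimes_AM_{\zeta}$. By
Lemma~\ref{product}, the charges of $\gr(A\bx A)$ lie in $\{0,-1,\dots,-d\}$, the
component $\gr_0(A\bx A)$ is $\one$, and $\gr_{-d}(A\bx A)$ is simple or zero.

\subsection{Rigidity}
Let $\ev:[X,V]\bx X\to V$ be the evaluation, and let
$$\varphi_{X,Y}:Y\bx[X,V]\to[X,Y]$$
be adjoint to $\id_Y\bx\ev$. If the morphism $V\to[X,X]$ adjoint to $\id_X$
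factors through $\varphi_{X,X}$, then $X$ is rigid. Indeed, the factorization is
a coevaluation satisfying one triangle identity, and the other identity follows
from the universal property of $\ev$. Conversely, if $X$ or $Y$ is rigid, then
$\varphi_{X,Y}$ is an isomorphism. Recall that in a braided category left and
right duals coincide.

\subsubsection{}\begin{prop}{Arigid}
The object $A\in\cC$ is rigid.
\end{prop}
\begin{proof}
The left action of $A$ on itself makes $[A,V]$ a right $A$-module and $[A,A]$ a
bimodule. The morphism $\varphi:=\varphi_{A,A}$ from $P:=A\bx[A,V]$ to $[A,A]$
is a morphism of bimodules. So is the embedding $\iota:A\to[A,A]$ adjoint to the
multiplication. It suffices to show that $\iota$ factors through $\varphi$.

The contragredient of the vertex algebra $A$ is a simple $A$-module with the top
level $(\bigwedge\fg_{-1})^*$, so it is $M_{2\rho_1}$. The characters of the modules
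$W(E(\lambda))$ are linearly independent. By Proposition~\ref{filtration}, the
right module $[A,V]$ is therefore isomorphic to $M_{2\rho_1}$, up to parity. Hence
$P\cong(A\bx A)\otimes_AM_{2\rho_1}$. Since $2\rho_1(H)=d$, it follows
from~\ref{AA} that $P_{\leq0}$ is simple or zero.

For a bimodule $U$, the bimodule maps $U\to[A,A]$ correspond to the left module
maps $U=U\otimes_AA\to A$. By Proposition~\ref{filtration}, the simple bimodules
are the simple objects of $\cD$. Hence the socle of the bimodule $[A,A]$ is
$\iota(A)$, which is simple.

Since $V$ is simple, $\ev$ is surjective. So $\id_A\bx\ev$ is surjective and
$\varphi\neq0$. Thus the image of $\varphi$ contains the socle, and
$$\iota(A)\subset\varphi(P)_{\leq0}=\varphi(P_{\leq0}).$$
It follows that $\varphi$ maps $P_{\leq0}$ isomorphically onto $\iota(A)$.
\end{proof}

\subsubsection{Proof of part (i)}
Consider the bicategory of algebras and bimodules in $\cC$. Viewed as a
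$(V,A)$-bimodule or as an $(A,V)$-bimodule, $A$ has duals on both sides. On the
side of $A$ this holds because it is free of rank one, and on the side of $V$ by
Proposition~\ref{Arigid}. A local module $N$ has duals as an $(A,A)$-bimodule,
because $\cD$ is rigid. Hence the composite $(V,V)$-bimodule
$A\otimes_AN\otimes_AA=N$ has duals. Thus local modules are rigid in $\cC$.

Let $0\to X_1\to X\to X_2\to0$ be exact, with $X_1,X_2$ rigid. The maps
$\varphi$ give a morphism from the first to the second of the exact sequences
$$Y\bx X_2'\to Y\bx X'\to Y\bx X_1'\to0,\qquad
0\to[X_2,Y]\to[X,Y]\to[X_1,Y].$$
The outer maps are isomorphisms. Hence so is $\varphi_{X,Y}$, and $X$ is rigid.
By Proposition~\ref{filtration}, every $A$-module is therefore rigid in $\cC$.

Finally, let $X,Y\in\cC$ be arbitrary, and consider
$$A\bx Y\bx[X,V]\xrightarrow{\ \id\bx\varphi_{X,Y}\ }A\bx[X,Y]\longrightarrow
[X,A\bx Y].$$
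The second arrow is an isomorphism, since $A$ is rigid. The composition is
$\varphi_{X,A\bx Y}$, which is an isomorphism, since $A\bx Y$ is rigid. The functor
$A\bx-$ is exact, and it is faithful because $A'\bx A$ maps onto $V$. So
$\varphi_{X,Y}$ is an isomorphism, and $X$ is rigid. \qed

\subsection{The Hopf algebra}
\subsubsection{}
We recall two general facts.

(Y1) Let $\omega:\cT\to\cD$ be a monadic monoidal functor between rigid
categories, with a monoidal section $i$. Then $\cT$ is the category of left
modules in $\cD$ over a Hopf algebra $B$ in the Drinfeld centre of $\cD$. Here
$\omega$ is the forgetful functor and $i$ gives the trivial modules
(\cite{BLV}, Section 5).

(Y2) Let $B$ be a Hopf algebra in the braided category $\cD$. Then $\YD(B)$ is
the full subcategory of the Drinfeld centre of $B$-mod formed by the objects
$(Y,\sigma_{Y,-})$ such that $\sigma_{Y,N}=c_{Y,N}$ for all trivial modules
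$N$~\cite{Be}, \cite{La}. The forgetful functor $\YD(B)\to B$-mod has the right
adjoint $Z\mapsto B\otimes Z$, with the coaction $\Delta\otimes\id$ and the
counit $\epsilon\otimes\id$~\cite{LW}.

\subsubsection{}
Let $\cT$ be the category of left $A$-modules. Composing the action on $Z$ with
$c_{Z,A}$ makes $Z$ a bimodule, so $\cT$ is monoidal under $\otimes_A$. The
functor $F:\cC\to\cT$, $F(X):=A\bx X$, is exact, faithful and monoidal, and it is
left adjoint to the forgetful functor. The braidings $c_{X,Z}$ lift $F$ to a
braided functor from $\cC$ to the Drinfeld centre of $\cT$. For a local module
$N$ the braiding $c_{Z,N}$ descends to an isomorphism
$\tau_{Z,N}:Z\otimes_AN\to N\otimes_AZ$, natural in $Z\in\cT$. For $Z=F(X)$ it is
the half-braiding just mentioned, and for local $Z$ it is the braiding of $\cD$.

The product $\otimes_A$ is exact. Indeed, since $\bx$ is exact, the bar complex
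defines functors $\mathrm{Tor}^A_i(Z,N)$ with long exact sequences in both
variables. For $i>0$ they vanish if $N$ is local, because $-\otimes_AN$ then has both
adjoints. By Proposition~\ref{filtration} they vanish for all $N$. Each object of
$\cT$ is a cokernel of a morphism between the rigid objects $F(X)$; as
$\otimes_A$ is exact, $\cT$ is rigid.

By exactness, the filtration of $Z\otimes_AZ_1$ is the product of the filtrations
of the factors. So $\gr:\cT\to\cD$ is an exact faithful monoidal functor with the
section $W$. By naturality, $\gr\tau_{Z,N}=c_{\gr Z,N}$.

\subsubsection{}\label{Hopf}
Take a generic $\xi$ and set $Q:=F(M_{\xi})\otimes_AM_{-\xi}$. By~(\ref{adj}),
$$\Hom_{\cT}(Q,Z)=\Hom_{\cC}(M_{\xi},Z\otimes_AM_{\xi})=\Hom_{\cD}(\one,\gr Z).$$
Since $\cD$ is rigid, the functor $N\mapsto Q\otimes_AN$ is left adjoint to $\gr$.
So $\gr$ is monadic, and (Y1) identifies $\cT$ with the category of modules over
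$$B:=\gr Q\cong\gr(A\bx A).$$
The half-braiding $B\otimes N\to N\otimes B$ is the unique $B$-linear map which
is the identity on the trivial module $N$. Hence it equals
$\gr\tau_{Q,N}=c_{B,N}$, and $B$ is a Hopf algebra in $\cD$. It is graded by
$B(j):=\gr_{-j}Q$. By~\ref{AA}, $0\leq j\leq d$ and $B(0)=\one$.

By (Y2), the functor $\Phi:=\gr\circ F:\cC\to\cD$ lifts to an exact faithful
braided tensor functor $\cC\to\YD(B)$, which we also denote by $\Phi$. Since
$A\bx W(E)=(A\bx A)\otimes_AW(E)$, one has
\begin{equation}\label{PhiW}
\Phi(W(E))\cong B\otimes E\quad\text{ in }\cD.
\end{equation}

\subsection{Proof of part (ii)}
For $Z\in\cT$ the action $F(Z)\to Z$ gives a $B$-linear map
$\pr:\Phi(Z)\to\gr Z$. Let $\delta$ denote the coaction. By (Y2), $\pr$ is adjoint
to a morphism of Yetter--Drinfeld modules
$$\gamma_Z:=(\id\otimes\pr)\delta:\ \Phi(Z)\to B\otimes\gr Z.$$
The functors $F:\cC\to\cT$ and $\YD(B)\to\cT$ are exact and faithful and have
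right adjoints, so they are comonadic. The morphism of comonads induced by
$\Phi$ is $\gamma$. Thus it suffices to show that $\gamma_Z$ is an isomorphism.
By exactness we may assume that $Z=W(E)$, where $E\in\cD_a$. We write $\gamma_E$
for $\gamma_{W(E)}$ and set $Y:=\Phi(W(E))$.

By~(\ref{PhiW}), $\pr$ identifies the component of highest charge in $Y$ with
$E$. The coaction on $E\subset Y$ is trivial, since $B(j)$ has negative charge for
$j>0$.

\subsubsection{}\label{reduce}
The action of $A$ on $W(E)$ makes $Y$ a module over the graded algebra
$\Phi(A)$. The quotient of $Y$ by the action of the part of negative charge is
$\gr$ of the coequalizer of $A\bx A\bx W(E)\rightrightarrows A\bx W(E)$, so it
is $E$. By the graded Nakayama lemma the action $\Phi(A)\otimes E\to Y$ is
surjective. By~(\ref{PhiW}) both sides have the same length, so it is an
isomorphism. It respects the coactions and the maps $\pr$, and therefore it
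identifies $\gamma_E$ with $\gamma_{\one}\otimes\id_E$. Hence it is enough to find
one non-zero $E$ for which $\gamma_E$ is an isomorphism. By~(\ref{PhiW}),
surjectivity suffices.

\subsubsection{}\label{shap}
Let $\mathsf m$ and $S$ be the product and the antipode of $B$, and let $\act$ be
its action on $Y$. Applying $\id\otimes\pr$ to the Yetter--Drinfeld condition we
obtain the following equality of maps $B\otimes Y\to B\otimes E$:
\begin{equation}\label{YD}
(\mathsf m\otimes\id)(\id\otimes c_{E,B})(\gamma_E\act\otimes\id)
(\id\otimes c_{B,Y})(\Delta\otimes\id)=(\mathsf m\otimes\id)(\id\otimes\gamma_E).
\end{equation}
On $B\otimes E$ the right-hand side is the identity. By induction on $j$ this
determines the restriction $f_E$ of $\gamma_E\act$ to $B(j)\otimes E$. The antipode
axiom shows that the solution is
\begin{equation}\label{fE}
f_E=(\mathsf m\otimes\id)(\id\otimes S\otimes\id)
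(\id\otimes c_{E,B}c_{B,E})(\Delta\otimes\id)\in\End(B\otimes E).
\end{equation}

Take $E=E(\xi)$ with $\xi\in\fc^*$. The double braiding on $B(j)\otimes E$ is the
scalar $t^j$, where $t=e^{-2\pi i(\xi,\beta_0)/\kappa}$ can be any non-zero
number. Thus $f_E=g(t)\otimes\id$, where $g$ is a polynomial with coefficients in
the finite-dimensional algebra $\End(B)$, and $g(0)=\id$. For all but finitely
many $t$ the map $f_E$ is invertible, and then $\gamma_E$ is surjective. \qed

\subsection{Proof of part (iii)}
Let $p>h^{\#}$. We have to show that $B(1)=E(-\beta_0)$, that $B(j)$ has no
non-zero primitive subobjects for $j\geq2$, and that $B(1)$ generates $B$.

\subsubsection{}\label{topS}
The embedding $S(\lambda)\subset W(E(\lambda))$ induces a surjection
$F(S(\lambda))\to W(E(\lambda))$. Together with~(\ref{PhiW}) this shows that the
component of highest charge in $\Phi(S(\lambda))$ is $E(\lambda)$. If $P$ is a
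subobject with trivial coaction in a Yetter--Drinfeld module, then $B\cdot P$ is a
Yetter--Drinfeld submodule. By part (ii), $\Phi(S(\lambda))$ is simple, so
$\Phi(S(\lambda))=B\cdot E(\lambda)$.

\subsubsection{}
Let $V\subset U\subset A$, where $L:=U/V$ is simple. Suppose that the top level of
$L$ has positive conformal weight. Then the weight zero space of $U'$ is
one-dimensional and is killed by $\fg[t]$, so it generates a copy of $V$. This gives
$U\cong V\oplus L$, which contradicts Corollary~\ref{socle}(ii).

Hence the top level of $L$ lies in $\bigwedge\fg_{-1}/\CC$, the weight zero space
of $A/V$. The $\fg_1$-invariants of this space are $\fg_{-1}$. So $U$ contains the
fields $c_y$, and $L=L(-\beta_0)$. By~(\ref{typ}) and Corollary~\ref{socle}(i),
$L=S(-\beta_0)$. By~\ref{topS}, $\Phi(L)=B\cdot E(-\beta_0)$; it has highest charge
$-1$.

\subsubsection{}
Identify $\Phi(A)$ with $B$ by $\gamma_{\one}$. This map is multiplicative, since
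$\delta$ and $\pr$ are. It takes the coaction to $\Delta$ and, by~(\ref{YD}), the
action to the adjoint action.

By Lemmas~\ref{product}(ii) and~\ref{hwgeneric}, $B(1)$ is a highest weight
module of highest weight $-\beta_0$. It contains $E(-\beta_0)\subset\Phi(L)$, so
$B(1)=E(-\beta_0)$.

Let $P\subset B(j)$ be primitive, where $j\geq2$. Its image in
$\Phi(A/V)=B/\one$ has trivial coaction. By part (ii), $B\cdot P$ is the image under
$\Phi$ of a submodule of $A/V$. The charges of $B\cdot P$ are at most $-2$, whereas
$\Phi(L)$ has the charge $-1$ for every simple $L\subset A/V$. Hence $P=0$.

The vertex algebra $A$ is generated by $V$ and the fields $c_y$, since
$J_a=\pi(a)-\theta_a$. So $U$ generates $A$ as an algebra in $\cC$, and
$\Phi(U)=\one\oplus\ad(B)B(1)$ generates $B$. Therefore the augmentation ideal of
$B$ is generated by $B(1)$ as a two-sided ideal. By induction on $j$, each $B(j)$
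lies in the subalgebra generated by $B(1)$. \qed

\section{Application to fusion rules}
We denote by $\Gr(\cC)$ and $\Gr(\cD)$ the Grothendieck rings, in which a module is
identified with its parity shift.

\subsection{}\begin{cor}{fusion}
{\rm (i)} Up to parity, the modules $S(\lambda)$ with $E(\lambda)\in\cD$ form a
complete list of simple objects of $\cC$, without repetitions.

{\rm (ii)} The functor $\Phi$ embeds the ring $\Gr(\cC)$ in $\Gr(\cD)$. It takes
$W(E)$ to $B\otimes E$, and it takes $S(\lambda)$ to the image of the endomorphism
$f_{E(\lambda)}$ defined by~{\rm(\ref{fE})}.

{\rm (iii)} For $E\in\cD$ and $X\in\cC$ the module $W(E)\bx X$ has a filtration
whose associated graded module is $W(E\otimes\Phi(X))$. If the product is generic,
these two modules are isomorphic.
\end{cor}
\begin{proof}
By~\ref{topS}, $\Phi(S(\lambda))$ is the sum of $E(\lambda)$ and terms of lower
charge. With Proposition~\ref{simple} this gives (i) and the injectivity in (ii).
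For $E=E(\lambda)$ the isomorphism $\gamma_E$ takes $\Phi(S(\lambda))=B\cdot E$ to the
image of $f_E$. For (iii), apply Proposition~\ref{filtration} to
$W(E)\bx X=W(E)\otimes_AF(X)$ and use~\ref{blocks}.
\end{proof}

\subsection{}
From now on $\fg$ is $\fgl(m|n)$ or $\fsl(m|n)$, and $p>m$. For a partition
$n\geq\nu_1\geq\dots\geq\nu_m\geq0$ set
$$\tilde\nu:=\sum_j\nu'_j\delta_j-\sum_i\nu_i\varepsilon_{m+1-i}.$$
By skew Howe duality, the weights $\tilde\nu$ with $|\nu|=j$ are the highest
weights of $\bigwedge^j\fg_{-1}$, each of multiplicity one. Their
$\fsl_m$-components are distinct. Call $\nu$ {\em admissible} if
$\nu_1-\nu_m\leq p-m$.

\subsubsection{}\begin{prop}{explicit}
One has $B(j)\cong\bigoplus E(\tilde\nu)$, where the sum is taken over the admissible
$\nu$ with $|\nu|=j$.
\end{prop}
\begin{proof}
Decompose $B(j)$ into isotypic components with respect to the semisimple
factor of $\cD$ attached to $\fsl_m$. By Lemmas~\ref{product}(ii)
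and~\ref{hwgeneric}, $B(j)=\bigoplus B_{\nu}$, where $\nu$ is admissible and $B_{\nu}$ is
zero or a highest weight module of highest weight $\tilde\nu$. Since $\Phi$
preserves duals, $B'\cong\Phi(A')\cong B\otimes E(2\rho_1)$. Hence $B(d)\neq0$, and
the contragredient of a non-zero $B_{\nu}$ is again a highest weight module. So
$B_{\nu}$ is simple or zero, and it remains to show that $B_{\nu}\neq0$.

Since $B(1)$ generates $B$ and $B(d)\neq0$, all $B(j)$ are non-zero. This settles
the cases $m=1$ and $n=1$. Let $m,n\geq2$; then $p\geq3$. Up to an invertible
factor, $B(1)$ is the external product of the dual standard object $U$ for
$\fsl_m$ and the standard object $U_1$ for $\fsl_n$. The square of each of them
is the direct sum of a symmetric and an exterior part; the symmetric part of
$U^{\otimes2}$ is zero if $p=m+1$. Let $e$ be the projector onto the exterior part of
$U^{\otimes2}$, and let $e'$ be the projector onto the symmetric part of
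$U_1^{\otimes2}$. By the above description of $B(2)$, the product
$B(1)^{\otimes2}\to B(2)$ kills $e\otimes(1-e')$ and $(1-e)\otimes e'$. So it kills
$e\otimes1-1\otimes e'$.

The non-zero product $B(1)^{\otimes d}\to B(d)=E(-2\rho_1)$ amounts to a linear map
$$\psi:\Hom(\one,U^{\otimes d})\to\Hom(U_1^{\otimes d},\one).$$
It satisfies $\psi(e_if)=\psi(f)e_i'$, where $e_i,e_i'$ act on the factors
$i,i+1$. In a rigid semisimple category with the fusion rules of $\fsl_m$ of a
positive level, the $e_i$ generate $\End(U^{\otimes d})$~\cite{KaW}. So they act
irreducibly on $\Hom(\one,U^{\otimes d})$, and $\psi$ is injective.

Let $\nu$ be admissible, $|\nu|=j$. Removing the last box of the last column
preserves admissibility, so the simple object $U_{\nu}$ labelled by $\nu$ is a
summand of $U^{\otimes j}$. The complement of $\nu$ in the $m\times n$ rectangle is
admissible too, so $U_{\nu}'$ is a summand of $U^{\otimes(d-j)}$. The map $\psi$
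does not kill the morphism $\one\to U_{\nu}\otimes U_{\nu}'\to U^{\otimes d}$. By
associativity, the product $B(1)^{\otimes j}\to B(j)$ is non-zero on the
$U_{\nu}$-isotypic component. Hence $B_{\nu}\neq0$.
\end{proof}

Together with Corollary~\ref{fusion}(iii) this proves~(\ref{example}) whenever
$\xi,\zeta$ and $\xi+\zeta$ are generic.

\subsubsection{}
By (T3), $\Gr(\cD)$ is the quotient of the character ring of $\fg_0$ by the fusion
ideal of $\fsl_m$ of level $p-m$. Consider the quantum groups of $\fgl_m$ and
$\fgl_n$ for which $q^2$ has order $p$. Let $T(\nu)$ be the indecomposable tilting
modules over the first one, and let $L_q(\nu')$ be the simple modules over the
second one. Quantum skew Howe duality (\cite{D}, Chapter 4) gives
$$R_1:=\prod_{\beta\in\Delta_1^+}(1+e^{-\beta})=
\sum_{\nu}\ch T(\nu)^*\,\ch L_q(\nu').$$
If $\nu$ is admissible, then $T(\nu)$ is a Weyl module; otherwise $\ch T(\nu)$ lies
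in the fusion ideal~\cite{AP}. By Proposition~\ref{explicit}, $[B]=R_1$ in
$\Gr(\cD)$. We obtain the fusion rule
$$[W(E_1)]\cdot[W(E_2)]=W\bigl(R_1\cdot[E_1]\cdot[E_2]\bigr)\quad
\text{ for all }E_1,E_2\in\cD,$$
where $W$ is extended to $\Gr(\cD)$ by linearity.

\subsubsection{}
For $\fgl(2|2)\hat{}$, the superalgebra of~\cite{G1}, one has $\kappa=k$. Let
$k\geq4$ be an integer, and let $\xi,\zeta\in\fc^*$ and $\eta:=\xi+\zeta$ be
generic. Then~(\ref{example}) reads
$$\begin{array}{rl}
L(\xi)\bx L(\zeta)\cong&L(\eta)\oplus L(\eta+\delta_1-\varepsilon_2)\oplus
L(\eta+\delta_1+\delta_2-2\varepsilon_2)\\
&\oplus\,L(\eta+2\delta_1-\varepsilon_1-\varepsilon_2)\oplus
L(\eta+2\delta_1+\delta_2-\varepsilon_1-2\varepsilon_2)\oplus L(\eta-2\rho_1).
\end{array}$$
For $k=3$ the same formula holds without the third summand.

\end{document}
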